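\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\Ybar}{{\overline{Y}}}
\newcommand{\Fbar}{{\overline{F}}}
\newcommand{\Kbar}{{\overline{K}}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}

\title{Linear Chabauty bounds for points of bounded degree on curves}
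\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a fixed prime of good reduction, Coleman's bound for the number of rational points on a curve $X$ of small Mordell--Weil rank is linear in the genus $g$. Points of degree $d$ are usually studied by applying Chabauty's method to $\Sym^d X$, where the number of residue disks alone can be of order $g^d$. We show that the linear bound nevertheless persists in every degree. Let $r$ be the rank, and let $q$ be the norm of an unramified prime of good reduction at which $X$ acquires no new maps of small degree. Then all but $O_d(q^d+gq^{d/2})$ of the closed points of degree at most $d$ are pulled back from a single curve of genus $O_d(r+1)$. The constants are effective and depend only on $d$. The proof is $p$-adic, and it needs no assumption on the zero locus of the Coleman integrals. Together with the uniform Mordell--Lang theorem, this bounds the number of closed points of degree at most $d$ outside the special set by $O_d(q^d+gq^{d/2})+O_{d,r}(1)$, in every rank.
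\end{abstract}

\maketitle

\section{Introduction}

All curves in this paper are smooth, projective and geometrically integral unless we say otherwise. We fix an integer $d\geq 1$ and a curve $X$ of genus $g\geq 2$ over a number field $K$. Its Jacobian is $J$, and $r$ is the rank of $J(K)$. The letter $\mathfrak p$ always denotes a prime of $K$ that is unramified over $\Q$ and at which $X$ has good reduction. We write $p$ for its residue characteristic, $q$ for its norm, and $\Xbar$ for the geometric special fibre. Our model is the following result.

\begin{theorem}[\cite{Col85}]
\label{T: Coleman}
If $K=\Q$, $r<g$ and $p>2g$, then $\#X(\Q)\leq \#X(\F_p)+2g-2$.
\end{theorem}

By the Weil bound, the right side is $O(p+gp^{1/2})$. We will prove a bound of the same shape for closed points of degree at most $d$, in terms of the quantity
\[
B:=q^d+gq^{d/2}.
\]

A closed point of degree $e$ is a rational point of $\Sym^eX$. There may be infinitely many of these, but by Faltings' theorem \cite{Fal94} all but finitely many are special in the following sense.

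\begin{defn}[\cite{Lan91}]
The \textbf{special set} of a projective variety $V$ over $K$ is the Zariski closure of the union of the images of the nonconstant rational maps from connected algebraic groups to $V_{\Kbar}$. We call a closed point of degree $e$ on $X$ \textbf{special} if it lies in the special set of $\Sym^eX$.
\end{defn}

For $r\leq g-d$, Park \cite{Par16} approached the nonspecial rational points of $\Sym^dX$ by counting the common zeros of $d$ power series in $d$ variables on each residue disk. The resulting bound depends on an assumption about the analytic zero locus, and it requires a further hypothesis identified in \cite{GM17}; see also \cite[\S1.2]{CP23}. Moreover, $\Sym^dX$ can have on the order of $g^d$ residue disks, so a sum of local bounds over all of them cannot be expected to be linear in $g$.

Our only condition on the prime concerns maps of small degree from $\Xbar$. Let $\calO$ be the valuation ring of $\overline{\Q}_p$.

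\begin{defn}
\label{D: admissible}
A \textbf{$d$-contraction} of a curve $C$ over $\overline{\F}_p$ is a separable morphism of curves $\varphi\colon C\to C'$ such that $2\leq\deg\varphi\leq d$ and $2d\,(g(C')+1)\leq g(C)$.

A smooth projective curve $\calX$ over $\calO$ is \textbf{$d$-admissible} if every $d$-contraction $\varphi$ of its special fibre lifts to a finite morphism $\calX\to\calY$, where $\calY$ is a $\lfloor d/\deg\varphi\rfloor$-admissible smooth projective curve over $\calO$. The prime $\mathfrak p$ is \textbf{$d$-admissible} for $X$ if the smooth model of $X$ at $\mathfrak p$ is $d$-admissible over $\calO$.
\end{defn}

The recursion terminates because there are no $1$-contractions. The condition is empty if $\Xbar$ has no $d$-contraction. It holds for all but finitely many $\mathfrak p$, and for every $\mathfrak p$ if $X$ is hyperelliptic (Lemma~\ref{L: admissible}). In particular, $p=2$ is allowed. Here is our main theorem.

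\begin{theorem}
\label{T: main}
There are effectively computable constants $C_1(d)$ and $C_2(d)$, depending only on $d$, with the following property. If $\mathfrak p$ is $d$-admissible for $X$, then one of the following holds.
\begin{itemize}
\item[(a)] The curve $X$ has at most $C_2(d)B$ closed points of degree at most $d$.
\item[(b)] There is a nonconstant morphism $\pi\colon X\to Y$ over $K$, of degree at most $d$, with
\[
g(Y)<C_1(d)(r+1),
\]
such that all but at most $C_2(d)B$ of the closed points of degree at most $d$ on $X$ are of the form $\pi^*y$ for a closed point $y$ of $Y$.
\end{itemize}
\end{theorem}

The proof uses neither Faltings' theorem nor heights. If we apply the uniform Mordell--Lang theorem \cite{GGK21} to $Y$, the genus and the rank contribute separate terms to the count:

\begin{cor}
\label{C: nonspecial}
There is a constant $c(d,r)$, depending only on $d$ and $r$, such that if $\mathfrak p$ is $d$-admissible for $X$, then the number of nonspecial closed points of degree at most $d$ on $X$ is at most
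\[
C_2(d)\,(q^d+gq^{d/2})+c(d,r).
\]
\end{cor}

When $\Xbar$ is not a cover of small degree of a curve of small genus, the constants take a simple form. Let $\gamma$ be the least genus of a curve that receives a nonconstant morphism of degree at most $d$ from $\Xbar$. Then $\gamma\leq g$, with equality if $\Xbar$ has no separable map of degree $2,\ldots,d$ to a curve.

\begin{theorem}
\label{T: explicit}
If $\gamma\geq 120d^3(r+d^3)$, then the number of closed points of degree at most $d$ on $X$ is at most
\[
(4d)^{6d}\,(g/\gamma)^{d-1}\,(q^d+gq^{d/2}).
\]
\end{theorem}

For plane curves, the genus disappears from the bound altogether.

\begin{cor}
\label{C: plane}
Let $X$ be a plane curve whose equation defines a smooth plane curve modulo $\mathfrak p$. Suppose that $r\leq g/(32d^4)$ and that the degree of $X$ is sufficiently large in terms of $d$ and $q$. Then $X$ has at most $4dr+42d^3q^{2d}$ closed points of degree at most $d$.
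\end{cor}

These results have two limitations. First, if $g<C_1(d)(r+1)$, then Theorem~\ref{T: main} holds trivially with $Y=X$. Our effective bounds therefore cover ranks up to a fixed fraction of $g$, and not the whole range $r\leq g-d$. Second, like Theorem~\ref{T: Coleman}, they depend on a prime of good reduction. At a prime that is not $d$-admissible we obtain only a statement about the reductions of the points (Theorem~\ref{T: everyprime}). We have not tried to optimize the constants.

Chabauty's method for symmetric powers goes back to Klassen \cite{Kla93}, and Siksek \cite{Sik09} made it a practical tool for individual curves. Vemulapalli and Wang \cite{VW17} extended Park's conditional bound for $d=2$ to arbitrary reduction. The closest unconditional result that we know is due to Caro and Pasten; see \cite{BC25} for a refinement of their method.

\begin{theorem}[\cite{CP23}]
Suppose that $K=\Q$, $g\geq 3$, $r\leq 1$ and $p>(8g-10)^g$. If $\Xbar$ is not hyperelliptic and its Jacobian is simple, then
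\[
\#(\Sym^2X)(\Q)\leq \#(\Sym^2X)(\F_p)+\frac{p-1}{p-2}\,(p+4p^{1/2}+3)(4g-9)(g-1).
\]
\end{theorem}

For $d=2$, the hypotheses on $\Xbar$ in this theorem imply $\gamma=g$. Under them, Theorem~\ref{T: explicit} bounds the number of quadratic points by $O(p^2+gp)$ for all $r\leq g/960-8$, with no lower bound on $p$.

Diophantine approximation gives bounds in every rank. R\'emond's bound \cite{Rem00} is explicit but involves the height of $J$. The bound of Gao, Ge and K\"uhne \cite{GGK21} is uniform, but its dependence on $g$ is unspecified. For $d=1$, an explicit uniform bound was found by Yu, Yuan and Zhou \cite{YYZ26}. The principle that points of small degree on a curve of large genus come from a cover appears in \cite{AH91}, \cite{Voj92}, \cite{KV25} and \cite{KS25}. Those results allow finitely many exceptions and do not count them.

The proof combines three ideas. The first is to stay on the curve and treat many closed points at once. Each closed point gives one linear relation among the $p$-adic logarithms of its conjugates, modulo a fixed space of dimension at most $r$. If $n$ closed points lie in $w$ residue disks, these relations produce a linear system on $\Xbar$ of degree about $dn$ and dimension at least $n-r-w$. This step is a dual form of Stoll's refinement of Coleman's bound \cite[\S6]{Sto06}. The second idea is that such a linear system forces $\Xbar$ to be a cover, by Castelnuovo's genus bound, provided that $n$ is much larger than $r+w$ and much smaller than $g$. Castelnuovo's bound is used in a similar way, for infinite families of points, in \cite{AH91} and \cite{KV25}. The two requirements on $n$ conflict, because the number of residue disks can exceed $g$. The third idea removes the conflict. We divide the disks into blocks whose size is a small multiple of $g$, and we pigeonhole on the at most $d$ blocks that a closed point meets. For fixed $q$, this costs only a bounded factor.

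In \S\ref{S: Chabauty} we pass from relations among logarithms to linear systems. In \S\ref{S: counting} we prove Theorem~\ref{T: explicit}. Covers are treated in \S\ref{S: covers}, which contains the proof of Theorem~\ref{T: main}. In \S\ref{S: applications} we deduce the two corollaries, as well as a linear independence theorem for $p$-adic points.

\section{Chabauty on finite sets of points}
\label{S: Chabauty}

Let $F=K_{\mathfrak p}$, identify $\Fbar$ with $\overline{\Q}_p$, and fix a $K$-embedding $\Kbar\subset\Fbar$. We normalize the valuation by $v(p)=1$ and write $k$ for the residue field of $\calO$. Let $\calX$ be the smooth projective model of $X$ over $\calO_F$, so that $\Xbar=\calX_k$. The fibres of the reduction map $\red\colon X(\Fbar)\to\Xbar(k)$ are the \textbf{residue disks}.

\subsection{Classical Chabauty}

We recall the facts that we need; see \cite{MP12} or \cite[\S6]{Sto06}. Let $T$ be the dual of $H^0(X_{\Fbar},\Omega^1)$. This is the Lie algebra of $J_{\Fbar}$, and the $p$-adic logarithm is a homomorphism $\log\colon J(\Fbar)\to T$. Let $K_X$ be a canonical divisor, and put
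\[
\lambda(P):=\frac{1}{2g-2}\log\,[(2g-2)P-K_X]\qquad (P\in X(\Fbar)).
\]
Then $\lambda(P)-\lambda(Q)=\log[P-Q]$.

For each $x\in\Xbar(k)$, choose a local coordinate $t=t_x$ on $\calX$ at $x$, defined over a finite unramified extension of $F$. It identifies the residue disk of $x$ with the maximal ideal of $\calO$. Since $F/\Q_p$ is unramified, a point $P$ of this disk with $[F(P):F]\leq e$ satisfies $v(t(P))\geq 1/e$. Every $\omega\in H^0(\calX,\Omega^1)$ has an expansion $\sum_{j\geq 1}a_{x,j}(\omega)t^{j-1}dt$ with integral coefficients, and for $P,Q$ in the disk,
\begin{equation}
\label{E: tiny}
\langle\lambda(P)-\lambda(Q),\omega\rangle=\sum_{j\geq 1}a_{x,j}(\omega)\,\frac{t(P)^j-t(Q)^j}{j}.
\end{equation}

Let $\Lambda\subseteq T$ be the $\Fbar$-span of $\log J(K)$. Its dimension is at most $r$.

\begin{defn}
A \textbf{dependent set} is a nonempty $\Gal(\Fbar/F)$-stable subset $R\subset X(\Fbar)$ with $\#R\leq d$, such that the vectors $\lambda(P)$, for $P\in R$, are linearly dependent in $T/\Lambda$.
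\end{defn}

Let $D$ be a closed point of $X$ of degree $e\leq d$, and let $R$ be its set of $\Fbar$-points. The class of $(2g-2)D-eK_X$ lies in $J(K)$, so $\sum_{P\in R}\lambda(P)\in\Lambda$. Thus $R$ is a dependent set. Distinct closed points give \emph{disjoint} dependent sets, and so our task is to bound the size of a family of pairwise disjoint dependent sets.

\subsection{Power sums on a residue disk}

For integers $e,L\geq 1$, put
\[
\nu_e(L):=\Bigl\lfloor\Bigl(1+\frac{1}{2d}\Bigr)L\Bigr\rfloor+5de^2.
\]
The following lemma takes the place of the usual Newton polygon estimate.

\begin{lemma}
\label{L: powersums}
Let $t_1,\ldots,t_L\in\Fbar$ be distinct, with $v(t_i)\geq 1/e$. Let $c_1,\ldots,c_L\in\Fbar$ have sum zero and be not all zero. For $j\geq 1$, put $b_j=j^{-1}\sum_i c_it_i^j$. Then the $b_j$ tend to zero and are not all zero, and every index $j$ at which $v(b_j)$ is minimal satisfies $j\leq\nu_e(L)$.
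\end{lemma}

\begin{proof}
Put $s_j=\sum_i c_it_i^j$ for $j\geq 0$, so that $s_0=0$. The Vandermonde determinant of the $t_i$ is nonzero, so $s_1,\ldots,s_{L-1}$ are not all zero. Let $\mu$ be the minimum of $v(s_j)-j/e$ over $1\leq j\leq L-1$, and suppose that it is attained at $j_0$.

Let $\sigma_i$ be the $i$-th elementary symmetric function of $t_1,\ldots,t_L$. Then $v(\sigma_i)\geq i/e$, and $s_j=\sum_{i=1}^L(-1)^{i-1}\sigma_is_{j-i}$ for $j\geq L$. By induction, $v(s_j)\geq\mu+j/e$ for all $j$. In particular $b_j\to 0$. If $v(b_j)$ is minimal, then
\[
\mu+\frac{j}{e}-v(j)\leq v(b_j)\leq v(b_{j_0})\leq\mu+\frac{j_0}{e},
\]
and hence $j\leq L+e\,v(j)$. Now $v(j)\leq\log_2j\leq 2\sqrt j$, and
\[
2e\sqrt j\leq\frac{j}{2d+1}+(2d+1)e^2.
\]
Therefore $j\leq(1+\frac1{2d})L+\frac{(2d+1)^2}{2d}e^2$. Since $(2d+1)^2/(2d)\leq 5d$, the lemma follows.
\end{proof}

\subsection{Relations and linear systems}

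For a finite set $S\subset X(\Fbar)$ and a subspace $\Lambda'\subseteq T$, let
\[
\Rel(S,\Lambda'):=\Bigl\{c\in\Fbar^{\,S}:\sum_{P\in S}c_P\lambda(P)\in\Lambda'\Bigr\}.
\]
If $S$ contains $n$ pairwise disjoint dependent sets, then $\dim\Rel(S,\Lambda)\geq n$, because nonzero vectors with disjoint supports are independent. The next proposition bounds this dimension from above. It is the version of \cite[\S6]{Sto06} that we need.

\begin{prop}
\label{P: relations}
Let $S\subset X(\Fbar)$ be a finite set of points of degree at most $e$ over $F$. For $x\in\red S$, let $L_x$ be the number of points of $S$ that reduce to $x$, and let
\[
E:=\sum_{x\in\red S}\nu_e(L_x)\,x,
\]
a divisor on $\Xbar$. Then for every subspace $\Lambda'\subseteq T$,
\[
\dim\Rel(S,\Lambda')\leq\dim\Lambda'+\#\red S+h^0(\Xbar,E)-1.
\]
\end{prop}

\begin{proof}
Let $W$ be the space of those $c\in\Rel(S,0)$ whose coordinates sum to zero on each residue disk. Its codimension in $\Rel(S,\Lambda')$ is at most $\dim\Lambda'+\#\red S$. So it is enough to prove that $\dim W\leq h^0(E)-1$.

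For $c\in W$, $x\in\red S$ and $j\geq 1$, put
\[
b_{x,j}(c)=\frac1j\sum_{P\in S,\ \red P=x}c_P\,t_x(P)^j.
\]
By \eqref{E: tiny} and the definition of $W$,
\begin{equation}
\label{E: orthogonal}
\sum_{x\in\red S}\ \sum_{j\geq 1}a_{x,j}(\omega)\,b_{x,j}(c)=0\qquad\text{for all }\omega\in H^0(\calX,\Omega^1).
\end{equation}
Let $\beta(c)\in\Fbar^{\,\deg E}$ be the vector formed by the $b_{x,j}(c)$ with $j\leq\nu_e(L_x)$. Apply Lemma~\ref{L: powersums} on each disk on which $c$ is nonzero. It shows that the linear map $\beta$ is injective on $W$. It also shows that if $\beta(c)$ is integral, then every omitted $b_{x,j}(c)$ has positive valuation.

Let $\overline W\subseteq k^{\deg E}$ be the reduction of $\beta(W)\cap\calO^{\deg E}$. Reduction preserves the dimension of a linear subspace, so $\dim\overline W=\dim W$. The reductions of the forms $\omega$ span $H^0(\Xbar,\Omega^1)$. Reducing \eqref{E: orthogonal}, we find that $\overline W$ is orthogonal to the image of the map
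\[
H^0(\Xbar,\Omega^1)\longrightarrow k^{\deg E}
\]
that records the first $\nu_e(L_x)$ Taylor coefficients at each $x$. By Riemann--Roch, this image has dimension $g-h^0(K_{\Xbar}-E)=\deg E+1-h^0(E)$. Hence $\dim\overline W\leq h^0(E)-1$.
\end{proof}

\section{Geometry of the special fibre}
\label{S: counting}

In this section we prove Theorem~\ref{T: explicit}. We first treat dependent sets that occupy few residue disks, and then reduce the general case to that one.

\subsection{Castelnuovo's inequalities}

We use two classical results, both valid over an algebraically closed field $k$ of any characteristic.

\begin{theorem}[Castelnuovo; see \cite{Rat87} for positive characteristic]
\label{T: Castelnuovo}
A possibly singular integral curve of degree $\delta$ that spans $\PP^s$, where $s\geq 2$, has geometric genus at most
\[
\sum_{j\geq 1}\max\{0,\ \delta-1-j(s-1)\}\leq\frac{(\delta-1)^2}{2(s-1)}.
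\]
\end{theorem}

\begin{theorem}[Castelnuovo--Severi; \cite{Sti09}, Theorem 3.11.3]
\label{T: CS}
Suppose that a function field $M$ in one variable over $k$ is the compositum of two subfields containing $k$, of finite indices $m_1,m_2$ and genera $g_1,g_2$. Then
\[
g(M)\leq m_1g_1+m_2g_2+(m_1-1)(m_2-1).
\]
\end{theorem}

\begin{lemma}
\label{L: largesystem}
Let $E$ be an effective divisor on $\Xbar$, and let $s=h^0(E)-1$. If $\deg E<(d+1)s$, then $\gamma<(d+1)\deg E$.
\end{lemma}

\begin{proof}
The hypothesis gives $s\geq 1$. The linear system $|E|$ maps $\Xbar$, with some degree $m$, onto a possibly singular curve of degree $\delta$ that spans $\PP^s$. We have $\delta\geq s$ and $m\delta\leq\deg E$, so $m\leq d$. Thus $\gamma$ is at most the geometric genus of the image. This genus is zero if $s=1$. If $s\geq 2$, then $2(s-1)\geq s$, and Theorem~\ref{T: Castelnuovo} bounds it by $(\deg E)^2/s<(d+1)\deg E$.
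\end{proof}

\begin{prop}
\label{P: fewdisks}
Let $w\geq 1$ be an integer such that $\gamma\geq 16d^3r+60d^5w$. Let $Z\subset\Xbar(k)$ have at most $w$ elements. Then a family of pairwise disjoint dependent sets whose reductions lie in $Z$ has at most $4dr+14d^3w$ members.
\end{prop}

\begin{proof}
Otherwise, let $S$ be the union of exactly $n=4dr+14d^3w+1$ members of the family. The points of $S$ have degree at most $d$ over $F$. Proposition~\ref{P: relations}, with $e=d$ and $\Lambda'=\Lambda$, gives a divisor $E$ with
\[
\deg E\leq\bigl(d+\tfrac12\bigr)n+5d^3w,\qquad h^0(E)-1\geq n-r-w.
\]
Since $n/2>2dr+7d^3w\geq(d+1)(r+w)+5d^3w$, we have $\deg E<(d+1)(n-r-w)$. So Lemma~\ref{L: largesystem} applies, and
\[
\gamma<(d+1)^2n\leq 4d^2(4dr+15d^3w).
\]
This contradicts the hypothesis.
\end{proof}

\subsection{Reducing the number of residue disks}

\begin{lemma}
\label{L: blocks}
Let $u$ be an integer with $1\leq u\leq g$. There is a collection of at most $(8g/u)^dB/g$ subsets of $\Xbar(k)$, each with at most $du$ elements, such that the reduction of every dependent set is contained in one of them.
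\end{lemma}

\begin{proof}
By the Weil bound, $\Gal(k/\F_q)$ has at most $q^j+1+2gq^{j/2}$ orbits of length $j$ on $\Xbar(k)$. For each $j\leq d$, divide these orbits into as few groups as possible, with at most $u$ orbits in each group. Call the union of the orbits in one group a block of type $j$. Such a block has at most $ju$ points, and the number of blocks of type $j$ is at most
\[
\frac{q^j+2gq^{j/2}+u}{u}\leq\frac{4g}{u}\,q^{j/2}\max\{1,q^{j/2}/g\}.
\]
Our collection consists of the unions of blocks of types $j_1,\ldots,j_m$, for all sequences of positive integers with $j_1+\cdots+j_m\leq d$. Each such union has at most $du$ points. The reduction of a dependent set is a union of orbits whose lengths sum to at most $d$, so it lies in one of them.

There are fewer than $2^d$ sequences $(j_1,\ldots,j_m)$. For each of them we have
\[
\prod_i\max\{1,q^{j_i/2}/g\}\leq\max\{1,q^{d/2}/g\}.
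\]
So each sequence accounts for at most $(4g/u)^d\max\{q^{d/2},q^d/g\}\leq(4g/u)^dB/g$ unions.
\end{proof}

Since closed points give disjoint dependent sets, the following statement contains Theorem~\ref{T: explicit}.

\begin{theorem}
\label{T: local}
If $\gamma\geq 120d^3(r+d^3)$, then a family of pairwise disjoint dependent sets has at most $(4d)^{6d}(g/\gamma)^{d-1}B$ members.
\end{theorem}

\begin{proof}
Let $u=\lfloor\gamma/(120d^6)\rfloor$. Then $1\leq u\leq g$ and $u\geq\gamma/(240d^6)$. With $w=du$, both $16d^3r$ and $60d^5w$ are at most $\gamma/2$. By Proposition~\ref{P: fewdisks}, each of the sets provided by Lemma~\ref{L: blocks} contains the reductions of at most $4dr+14d^3w\leq\gamma$ members of the family. The size of the family is therefore at most
\[
\gamma\,\Bigl(\frac{1920\,d^6g}{\gamma}\Bigr)^{d}\,\frac{B}{g}\leq(4d)^{6d}\,(g/\gamma)^{d-1}B.\qedhere
\]
\end{proof}

\section{Comparison of covers on the special and generic fibres}
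\label{S: covers}

We now allow $\gamma$ to be small. Put
\[
A=50d^9,\qquad a=A^{\lfloor\log_2d\rfloor},\qquad C_1(d)=240\,a\,d^6,\qquad \theta=\lfloor g/(2a)\rfloor.
\]
If $g\geq C_1(d)(r+1)$, then $\theta\geq 120d^6(r+1)$ and $\theta\geq g/(4a)$. If in addition $\gamma>\theta$, then Theorem~\ref{T: local} shows that the number of closed points of degree at most $d$ is at most
\begin{equation}
\label{E: nocover}
(4d)^{6d}(4a)^{d-1}B.
\end{equation}
In \S\S\ref{SS: choice}--\ref{SS: lift} we consider the remaining case, and so we assume that
\begin{equation}
\label{E: standing}
g\geq C_1(d)(r+1)\qquad\text{and}\qquad\gamma\leq\theta.
\end{equation}
This forces $d\geq 2$.

\subsection{Choosing the cover}
\label{SS: choice}

The curve $\Xbar$ may have many maps of small degree. We select one through which all functions of small degree factor.

\begin{lemma}
\label{L: choice}
There are a $d$-contraction $\varphi\colon\Xbar\to\Ybar$ and an integer $\tau$ with $\theta\leq\tau\leq g$ and $g(\Ybar)\leq\tau$, such that
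\begin{equation}
\label{E: saturated}
H^0(\Xbar,\varphi^*G)=\varphi^*H^0(\Ybar,G)
\end{equation}
for every effective divisor $G$ on $\Ybar$ of degree at most $25d^7\tau$.
\end{lemma}

\begin{proof}
Since $\gamma\leq\theta$, the field $k(\Xbar)$ has a subfield $M_0\supset k$ of index at most $d$ and genus at most $\theta$. Suppose that $M_i$ has been chosen, with genus at most $A^i\theta$. If $M_i$ is properly contained in a subfield of $k(\Xbar)$ of genus at most $A^{i+1}\theta$, let $M_{i+1}$ be such a subfield. The index is at least halved at each step, so the process stops at some $i\leq\log_2d$.

Put $\tau=A^i\theta$, and let $\varphi\colon\Xbar\to\Ybar$ correspond to $M=M_i$. We have $g(\Ybar)\leq\tau\leq a\theta\leq g/2$, so $M\neq k(\Xbar)$. By construction, every field $M'$ with $M\subsetneq M'\subseteq k(\Xbar)$ has genus greater than $A\tau$. Taking $M'=k(\Xbar)$ gives $g>A\tau\geq 2d(g(\Ybar)+1)$. If $\varphi$ were inseparable, then $M'=M^{1/p}$ would lie in $k(\Xbar)$ and have the same genus as $M$, which is impossible. So $\varphi$ is a $d$-contraction.

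Finally, suppose that some $f\in H^0(\Xbar,\varphi^*G)$ is not in $M$, and let $M'=M(f)$. On the curve with function field $M'$, the polar divisor of $f$ is bounded by the pullback of $G$. Hence $[M':k(f)]\leq d\deg G$. Theorem~\ref{T: CS}, applied to $M$ and $k(f)$, gives
\[
g(M')\leq d\tau+d^2\deg G\leq A\tau,
\]
a contradiction.
\end{proof}

We fix $\varphi$ and $\tau$ as in the lemma. Note that $r\leq\tau$ and $g/\tau\leq 4a$. By Lemma~\ref{L: blocks} with $u=\tau$, there are at most
\begin{equation}
\label{E: numberofZ}
(32a)^dB/g
\end{equation}
sets $Z\subset\Xbar(k)$, each with $\#Z\leq d\tau$, such that every dependent set reduces into one of them. In what follows, a \textbf{fibre} of a morphism means the set-theoretic preimage of a geometric point.

\subsection{Arbitrary primes of good reduction}

The next theorem is not needed for Theorem~\ref{T: main}, but it holds whether or not $\mathfrak p$ is admissible.

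\begin{theorem}
\label{T: everyprime}
Assume \eqref{E: standing}. For all but at most $2d^{d+1}(32a)^dB$ of the closed points of degree at most $d$ on $X$, the reduction contains a fibre of $\varphi$.
\end{theorem}

\begin{proof}
Let $R_1,\ldots,R_n$ be disjoint dependent sets that reduce into a set $Z$ with $\#Z\leq d\tau$, and suppose that no $\red R_i$ contains a fibre of $\varphi$. By \eqref{E: numberofZ} and $\tau\leq g$, it is enough to show that $n\leq 2d^{d+1}\tau$.

For each $y\in\varphi(Z)$, choose $x_y\in\varphi^{-1}(y)$ uniformly and independently at random. The set $\red R_i$ meets at most $d$ fibres, and it omits at least one of the at most $d$ points in each. So it avoids all the $x_y$ with probability at least $d^{-d}$. Fix a choice for which at least $n/d^d$ of the sets $\red R_i$ avoid all the $x_y$.

Suppose that $n_0=r+d\tau+1$ of them do so. Let $S$ be the union of the corresponding $R_i$, and let $E$ be the divisor of Proposition~\ref{P: relations} with $e=d$. Then $\deg E\leq(d+\frac12)n_0+5d^4\tau\leq 25d^7\tau$ and $E\leq\varphi^*\varphi_*E$. By \eqref{E: saturated}, every element of $H^0(\Xbar,E)$ is pulled back from $\Ybar$, so its set of poles is a union of fibres. The support of $E$ lies in $Z$ and avoids the $x_y$, so it contains no fibre. Hence $h^0(E)=1$, and Proposition~\ref{P: relations} gives $n_0\leq r+d\tau$, which is false. We conclude that $n\leq d^d(r+d\tau)\leq 2d^{d+1}\tau$.
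\end{proof}

\subsection{Covers that lift}
\label{SS: lift}

In this subsection we suppose that $\varphi$ is the special fibre of a finite morphism $\calX_{\calO}\to\calY$ of smooth projective curves over $\calO$. Let $\pi\colon X_{\Fbar}\to Y$ be its generic fibre. Then $\deg\pi=\deg\varphi$ and $g(Y)=g(\Ybar)$. If a divisor $G$ on $Y$ has reduction $\overline G$, then $\pi^*G$ has reduction $\varphi^*\overline G$.

\begin{lemma}
\label{L: descent}
The morphism $\pi$ is the base change of a morphism from $X$ to a curve over $K$.
\end{lemma}

\begin{proof}
We claim that $\pi^*\Fbar(Y)$ is the subfield of $\Fbar(X)$ generated by the functions of degree at most $3d\tau$. The field $\Fbar(Y)$ is generated by functions of degree at most $2g(Y)+1\leq 3\tau$, which gives one inclusion. Conversely, let $f\in\Fbar(X)$ have degree at most $3d\tau$. Choose a divisor $G$ on $Y$ of degree exactly $3d\tau$ that dominates the pushforward of the polar divisor of $f$. Then $f\in H^0(X_{\Fbar},\pi^*G)$. By semicontinuity, \eqref{E: saturated} and Riemann--Roch,
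\[
h^0(X_{\Fbar},\pi^*G)\leq h^0(\Xbar,\varphi^*\overline G)=h^0(\Ybar,\overline G)=\deg G+1-g(Y)=h^0(Y,G).
\]
So $f$ is pulled back from $Y$, and the claim follows.

By the claim, $\pi^*\Fbar(Y)$ is stable under the group $\Aut(\Fbar/K)$ of all field automorphisms of $\Fbar$ over $K$. Let $m=\deg\pi$. The morphism $X_{\Fbar}\to\Sym^mX_{\Fbar}$ given by $P\mapsto\pi^*\pi(P)$ depends only on this subfield, so it is invariant under $\Aut(\Fbar/K)$. The fixed field of this group is $K$, and hence the morphism is defined over $K$. The normalization of its image is the required model of $Y$.
\end{proof}

From now on, $\pi\colon X\to Y$ denotes the morphism over $K$. To compare dependent sets with the fibres of $\pi$, we enlarge $S$ to a union of fibres. The fibres then supply relations of their own, and these use up almost all of the room allowed by Proposition~\ref{P: relations}.

\begin{prop}
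\label{P: relative}
A family of pairwise disjoint dependent sets, none of which contains a fibre of $\pi$, has at most $15d^8(32a)^dB$ members.
\end{prop}

\begin{proof}
By \eqref{E: numberofZ} and $\tau\leq g$, it is enough to derive a contradiction from the existence of $15d^8\tau$ such sets that reduce into a single set $Z$ with $\#Z\leq d\tau$.

For any one of these sets $R$, the set $\pi^{-1}\pi(R)$ has at most $d^2$ points. So $\pi(R)$ meets the images of at most $d^2$ of the sets, including $R$ itself. We can therefore select $n=15d^6\tau$ of them, say $R_1,\ldots,R_n$, whose images under $\pi$ are pairwise disjoint. Put
\[
S_Y=\bigcup_{i=1}^n\pi(R_i),\qquad S=\pi^{-1}(S_Y).
\]
Then $\#S_Y\leq dn$. By Lemma~\ref{L: descent}, each $\pi^{-1}\pi(R_i)$ is stable under $\Gal(\Fbar/F)$, so the points of $S$ have degree at most $d^2$ over $F$. Also $\red S\subseteq\varphi^{-1}\varphi(Z)$, so $\#\red S\leq d^2\tau$.

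\emph{Step 1: a lower bound for the space of relations.} Extend $\lambda$ linearly to divisors, and let $\Lambda'$ be the span of $\Lambda$ and all the vectors $\lambda(\pi^*Q)$ with $Q\in Y(\Fbar)$. A difference $\lambda(\pi^*Q)-\lambda(\pi^*Q')=\log\pi^*[Q-Q']$ lies in the image of the Lie algebra of the Jacobian of $Y$. Hence $\dim\Lambda'\leq r+g(Y)+1\leq 3\tau$.

The space $\Rel(S,\Lambda')$ contains the coefficient vector of $\pi^*Q$ for each $Q\in S_Y$. It also contains a nonzero vector supported on $R_i$ for each $i$. These $\#S_Y+n$ vectors are linearly independent. Indeed, the fibre over $Q\in S_Y$ meets only one $R_i$ and is not contained in it, so it has a point that lies in no $R_i$. Looking at this coordinate shows that $\pi^*Q$ cannot occur in a linear dependence. The remaining $n$ vectors have disjoint supports. Thus
\begin{equation}
\label{E: lower}
\dim\Rel(S,\Lambda')\geq\#S_Y+n.
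\end{equation}

\emph{Step 2: an upper bound for the linear system.} Let $E$ be the divisor attached to $S$ by Proposition~\ref{P: relations} with $e=d^2$. For $y\in\varphi(Z)$, let $N_y$ be the number of points of $S_Y$ that reduce to $y$, and put
\[
G=\sum_{y\in\varphi(Z)}\Bigl(\Bigl\lceil\Bigl(1+\frac1{2d}\Bigr)N_y\Bigr\rceil+5d^5\Bigr)\,y.
\]
Let $x\in\red S$ lie over $y$, and let $\epsilon_x\geq 1$ be the multiplicity of $x$ in $\varphi^*y$. If $Q$ reduces to $y$, then $\pi^*Q$ reduces to $\varphi^*y$, so at most $\epsilon_x$ points of $\pi^{-1}(Q)$ reduce to $x$. Therefore $L_x\leq\epsilon_xN_y$, and it follows that $E\leq\varphi^*G$. Moreover,
\[
\deg G\leq\#S_Y+\frac n2+6d^6\tau\leq\Bigl(15d+\frac{27}{2}\Bigr)d^6\tau\leq 25d^7\tau,
\]
since $d\geq 2$. So \eqref{E: saturated} applies, and
\begin{equation}
\label{E: upper}
h^0(\Xbar,E)-1\leq h^0(\Ybar,G)-1\leq\deg G\leq\#S_Y+\frac n2+6d^6\tau.
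\end{equation}

\emph{Step 3: comparison.} Substitute \eqref{E: lower} and \eqref{E: upper} into Proposition~\ref{P: relations}. The term $\#S_Y$ cancels, and we are left with
\[
\frac n2\leq(3+d^2+6d^6)\tau\leq 7d^6\tau.
\]
This contradicts $n=15d^6\tau$.
\end{proof}

\subsection{Proof of the main theorem}

We no longer assume \eqref{E: standing}.

\begin{proof}[Proof of Theorem~\ref{T: main}]
We use induction on $d$, with $C_1(d)$ as above. Note that $C_1$ is increasing, and we may take $C_2$ to be increasing as well.

If $g<C_1(d)(r+1)$, then (b) holds with $\pi$ the identity. If $g\geq C_1(d)(r+1)$ and $\gamma>\theta$, then (a) holds by \eqref{E: nocover}. For $d=1$ there are no other cases.

Now assume \eqref{E: standing}. Let $\varphi$ be as in Lemma~\ref{L: choice}, and put $d'=\lfloor d/\deg\varphi\rfloor<d$. Since $\mathfrak p$ is $d$-admissible, $\varphi$ lifts to a morphism onto a $d'$-admissible curve $\calY$. Lemma~\ref{L: descent} then gives $\pi\colon X\to Y$ over $K$.

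By Proposition~\ref{P: relative}, all but at most $15d^8(32a)^dB$ of the closed points $D$ of degree at most $d$ contain a fibre of $\pi$ among their geometric points. The group $\Gal(\Kbar/K)$ acts transitively on the geometric points of such a $D$, and it permutes the fibres of $\pi$. So $D$ is the full preimage of a closed point $y$ of $Y$. By Riemann--Hurwitz, $\pi$ has at most $2g+2d\leq(2d+2)B$ branch points. If $y$ is not one of them, then $D=\pi^*y$ and $\deg y\leq d'$.

If $g(Y)<C_1(d)(r+1)$, this proves (b). Otherwise $g(Y)\geq 2$. A curve of positive genus over $F$ that is dominated by a curve with good reduction has good reduction itself \cite[Corollary 4.10]{LL99}. By the uniqueness of smooth models, the smooth model of $Y$ becomes $\calY$ over $\calO$. Hence $\mathfrak p$ is $d'$-admissible for $Y$. The genus of $Y$ is at most $g$, and the Mordell--Weil rank of its Jacobian is at most $r$.

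We now apply the induction hypothesis to $Y$ and $d'$, at the cost of at most $C_2(d')B$ further exceptions. If (a) holds for $Y$, then it holds for $X$. If (b) holds for $Y$ with a morphism $\pi'$, then it holds for $X$ with $\pi'\circ\pi$, whose degree is at most $d'\deg\pi\leq d$. In every case it suffices to take $C_2(0)=0$ and
\[
C_2(d)=C_2(d-1)+(4d)^{6d}(4a)^{d-1}+15d^8(32a)^d+2d+2.\qedhere
\]
\end{proof}

It remains to justify the remarks that follow Definition~\ref{D: admissible}.

\begin{lemma}
\label{L: admissible}
All but finitely many $\mathfrak p$ are $d$-admissible for $X$. If $X$ is hyperelliptic, then every $\mathfrak p$ is $d$-admissible.
\end{lemma}

\begin{proof}
We prove the first assertion by induction on $d$, for all curves and number fields at once. Spread $X$ out to a smooth projective curve over $\calO_K[1/N]$. For each $h\leq g$ and $2\leq m\leq d$, consider the pairs consisting of a curve of genus $h$ and degree $2h+1$ in $\PP^{h+1}$ and a morphism of degree $m$ from a fibre of our model to that curve. By the theory of Hilbert schemes, these pairs are parametrized by a scheme of finite type over $\calO_K[1/N]$. After enlarging $N$, we may assume that these finitely many schemes are flat. For $\mathfrak p\nmid N$, each of their $k$-points then lifts to an $\calO$-point. Thus every $d$-contraction of $\Xbar$ lifts to a finite morphism $\calX_{\calO}\to\calY$.

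If $\calY$ has genus at most $1$, then its special fibre has no contractions, and there is nothing more to check. By the de Franchis--Severi theorem, $X$ dominates only finitely many curves of genus at least $2$ over an algebraically closed extension of $K$, and they are defined over number fields. By induction, they have the required admissibility once $p$ is large.

Now let $X$ be hyperelliptic. Its double cover of $\PP^1$ extends to a finite morphism $\calX_{\calO}\to\PP^1_{\calO}$. If a $d$-contraction $\varphi\colon\Xbar\to\Ybar$ did not factor through the special fibre of this morphism, then Theorem~\ref{T: CS} would give $g<d\,(g(\Ybar)+1)\leq g/2$. So $\varphi$ is the composite of the double cover with a map $\PP^1_k\to\PP^1_k$, and both maps lift.
\end{proof}

\section{Applications}
\label{S: applications}

\subsection{Nonspecial points}

We use the uniform Mordell--Lang theorem in the following form.

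\begin{theorem}[\cite{GGK21}, Theorem 1.1]
\label{T: GGK}
Let $V$ be an irreducible closed subvariety of a polarized abelian variety over $\overline{\Q}$, and let $\Gamma$ be a subgroup of finite rank $\rho$ of that abelian variety. Then $V\cap\Gamma$ is covered by at most $c^{1+\rho}$ translates of abelian subvarieties, each contained in $V$. Here $c$ depends only on $\deg V$ and the dimension of the abelian variety.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{C: nonspecial}]
In case (a) of Theorem~\ref{T: main} there is nothing to prove. In case (b), let $m=\deg\pi$. The morphism $\pi^*\colon\Sym^eY\to\Sym^{me}X$ is injective, so it maps the special set into the special set. It therefore suffices to bound, for each $e\leq d$, the number of nonspecial closed points $y$ of degree $e$ on $Y$, in terms of $d$ and $r$.

Such a point satisfies $h^0(y)=1$, since otherwise it lies on a projective space of positive dimension in $\Sym^eY$. In particular $g(Y)\geq 1$. Let $W_e\subseteq\Pic^eY$ be the image of $\Sym^eY$. The map $\Sym^eY\to W_e$ is an isomorphism over the open set on which $h^0=1$. Hence $y$ is determined by its class, and this class lies on no positive-dimensional translate of an abelian subvariety contained in $W_e$.

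Translate $W_e$ into the Jacobian of $Y$ by the class of one such point. All the classes in question then lie in the Mordell--Weil group, whose rank is at most $r$. The degree of $W_e$ for the theta polarization is at most $g(Y)!$, and $g(Y)<C_1(d)(r+1)$. Theorem~\ref{T: GGK} gives the required bound.
\end{proof}

\subsection{Plane curves}

\begin{proof}[Proof of Corollary~\ref{C: plane}]
Let $\delta$ be the degree of $X$, so that $g=(\delta-1)(\delta-2)/2$. Choose a subfield $M\subseteq k(\Xbar)$ of index at most $d$ and genus $\gamma$. After replacing $M$ by a suitable $M^{1/p^i}$, we may assume that $k(\Xbar)/M$ is separable. If $x,y$ are affine coordinates, the primitive element theorem gives $k(\Xbar)=M(x+cy)$ for some $c\in k$. The function $x+cy$ has degree at most $\delta$, so Theorem~\ref{T: CS} gives $\gamma\geq g/d-\delta$.

Every dependent set reduces into $\bigcup_{j\leq d}\PP^2(\F_{q^j})$, which has at most $w=3q^{2d}$ points. By hypothesis $16d^3r\leq g/(2d)$. For $\delta$ large in terms of $d$ and $q$, we also have $60d^5w+\delta\leq g/(2d)$. So Proposition~\ref{P: fewdisks} applies, and it gives the bound $4dr+42d^3q^{2d}$.
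\end{proof}

\subsection{Independence of $p$-adic points}

Theorem~\ref{T: local} does not require the points to be algebraic, and it places no restriction on the coefficients of the relations. It therefore has the following consequence.

\begin{cor}
Suppose that $\gamma\geq 120d^3(r+d^3)$. There is a set $\Sigma\subset X(K_{\mathfrak p})$ with
\[
\#\Sigma\leq d\,(4d)^{6d}(g/\gamma)^{d-1}B
\]
such that, for any $d$ distinct points $P_1,\ldots,P_d\in X(K_{\mathfrak p})\setminus\Sigma$, the classes $[(2g-2)P_i-K_X]$ are linearly independent over $\mathbb Z$ in $J(K_{\mathfrak p})/J(K)$.
\end{cor}

\begin{proof}
Let $\Sigma$ be the union of a maximal family of pairwise disjoint dependent sets contained in $X(K_{\mathfrak p})$. Theorem~\ref{T: local} gives the bound on $\#\Sigma$. A nontrivial relation among the classes would make $\{P_1,\ldots,P_d\}$ a dependent set disjoint from $\Sigma$, contrary to maximality.
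\end{proof}

\end{document}
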